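\documentclass[]{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\usepackage{thm-restate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\ER}{\ensuremath{\exists\mathbb{R}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\main}{\mathrm{main}}
\newcommand{\wit}{\mathrm{wit}}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Dimension of Geometric Hypergraphs: Sign Rank is Hard to Approximate within a Polynomial Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Every hypergraph can be represented by points and halfspaces in $\R^d$ once $d$ is large enough. The least such $d$ differs by at most one from the \emph{sign rank} of the incidence matrix. Computing the sign rank is known to be \ER-hard, but the known reductions only exclude approximation factors below $4/3$, while the best known algorithm for $N\times N$ matrices has factor $O(N/\log N)$.
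We prove that approximating the sign rank within a factor $N^c$ is \NP-hard, for an absolute constant $c>0$. The reduction is deterministic and does not use the PCP theorem.
Polynomial inapproximability follows for the least dimension in which a hypergraph is representable by halfspaces, balls or unit balls, and for the sphericity and the dot product dimension of a graph.

\keywords{Geometric hypergraph \and sign rank \and hardness of approximation \and halfspace \and ball \and sphericity.}
\end{abstract}

\section{Introduction}\label{sec:intro}

A common way to store or to display a set system is to turn its elements into points and its sets into simple regions, such as halfspaces or balls. Bertschinger, El~Maalouly, Kleist, Miltzow, and Weber~\cite{BEKMW} studied how hard it is to decide whether this can be done in a prescribed dimension, and showed that the problem is \ER-complete for many kinds of regions. Their work leaves room for a more modest goal, namely a representation whose dimension is not much larger than necessary.

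As an example, think of a search engine with a collection of documents and a list of queries, where the relevant documents are known for each query. The engine would like to store one vector per document and answer each query by a single linear inequality. Its cost is proportional to the length of the vectors. Vectors that are twice as long as the optimum would be acceptable, and even a logarithmic overhead might be.

We show that no efficient algorithm can give such a guarantee unless $\mathsf{P}=\NP$. Let us first make the question precise.

\paragraph{Problem Definition.}
Let $\F$ stand for closed halfspaces, closed balls, or closed unit balls. An \emph{$\F$-representation} of a hypergraph $H=(V,E)$ in $\R^d$ consists of points $p_v\in\R^d$ for $v\in V$ and sets $s_e\subseteq\R^d$ of type $\F$ for $e\in E$, such that $p_v\in s_e$ if and only if $v\in e$. We write $\dim_\F(H)$ for the least $d$ that admits one. An algorithm \emph{approximates} a parameter \emph{within a factor $\alpha$} if its output always lies between the true value and $\alpha$ times that value.

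\paragraph{Sign Rank.}
A \emph{sign matrix} has all its entries in $\{-1,+1\}$; no entry is zero or left unspecified. Its \emph{sign rank} is
\[
\sr(M)=\min\{\rank K \mid K \text{ is real and } K_{ij}M_{ij}>0 \text{ for all } i,j\}.
\]
If $M$ is the signed incidence matrix of $H$, then $\sr(M)$ is the least dimension of a representation by halfspaces whose boundaries contain the origin and avoid the points. All three numbers $\dim_\F(H)$ are within an additive constant of it.

\subsection{Results}

Our main result is a polynomial gap for the sign rank.

\begin{restatable}{theorem}{signrank}\label{thm:main}
There is a constant $c>0$ for which the following problem is \NP-hard under deterministic polynomial-time reductions. Given an $N\times N$ sign matrix $M$ and a positive integer $d$, distinguish $\sr(M)\le d$ from $\sr(M)>N^c d$.
\end{restatable}

The approximability of the sign rank was raised by Lee and Shraibman~\cite{LS}. Bhangale and Kopparty~\cite{BK} asked whether it can be computed up to a constant additive error, and, for the more general sign patterns with zeros, up to a constant factor. Theorem~\ref{thm:main} answers both questions negatively, assuming $\mathsf P\ne\NP$. To our knowledge, no factor of $4/3$ or more had been excluded before. The constant $c$ that we obtain is very small, and we do not try to optimize it.

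For geometric hypergraphs we get the following.

\begin{theorem}\label{thm:hyper}
There is a constant $c>0$ such that, for halfspaces, for balls, and for unit balls, it is \NP-hard to approximate $\dim_\F(H)$ within a factor $(|V|+|E|)^c$.
\end{theorem}

An affine map extends this to the translates, or the homothets, of one ellipsoid per dimension.

The result also carries over to geometric graphs. The \emph{sphericity} of a graph is the least $d$ such that its vertices can be placed in $\R^d$ with two vertices adjacent exactly if their distance is at most $1$. The \emph{dot product dimension} is defined likewise, with adjacency meaning an inner product of at least $1$.

\begin{theorem}\label{thm:graphs}
There is a constant $c>0$ such that it is \NP-hard to approximate the sphericity, or the dot product dimension, of an $N$-vertex graph within a factor~$N^c$.
\end{theorem}

Finally, the unbounded-error communication complexity of $M$ equals $\log_2\sr(M)\pm O(1)$~\cite{PS}. By Theorem~\ref{thm:main}, it is \NP-hard to compute it up to an additive error of $c'\log N$ for some $c'>0$. In particular, it has no polynomial-time approximation scheme unless $\mathsf P=\NP$.

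\paragraph{Organization.}
Section~\ref{sec:overview} outlines the reduction. Section~\ref{sec:geometry} derives Theorems~\ref{thm:hyper} and~\ref{thm:graphs} from Theorem~\ref{thm:main}. Sections~\ref{sec:sparse} and~\ref{sec:completion} treat two intermediate problems, and Section~\ref{sec:sign} proves Theorem~\ref{thm:main}. Two gadgets are analyzed in Appendix~\ref{app:gadgets}.

\subsection{Related work}

We review what is known about exact recognition, about approximation, and about the methods on which our proof builds.

\paragraph{Recognition in a Fixed Dimension.}
Tanenbaum, Goodrich, and Scheinerman~\cite{TGS} proved that recognizing halfspace hypergraphs is \NP-hard, by an argument that also gives \ER-hardness. Bertschinger et al.~\cite{BEKMW} treat translates of balls, ellipsoids and further convex sets, and add homothets in their journal version. Kang and M\"uller~\cite{KM} proved hardness of recognizing sphericity or dot product dimension at most $d$, for fixed $d\ge2$. In the language of matrices, Basri et al.~\cite{Basri} and Bhangale and Kopparty~\cite{BK} showed that testing $\sr(M)\le3$ is hard. These proofs start from stretchability problems and separate one dimension from the next. See~\cite{SCM} for a survey of \ER.

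\paragraph{Approximating Ranks.}
Alon, Moran, and Yehudayoff~\cite{AMY} approximate the sign rank within a factor $O(N/\log N)$. Kunisky and Yu~\cite{KY} give sum-of-squares lower bounds for a polynomial encoding of the problem. More is known when a matrix is constrained by equations rather than by signs. Chawin and Haviv prove inapproximability for orthogonality dimension and minrank~\cite{CH1} and for matrix completion~\cite{CH2}, and Guruswami, Ren, and Tang~\cite{GRT} do so for the minimum rank in a linear space of matrices. We do not use these results.

\paragraph{Lower Bounds on the Sign Rank.}
Forster~\cite{Forster} bounded the sign rank in terms of the spectral norm by moving a representation into isotropic position. Linial et al.~\cite{LMSS} related his bound to factorization norms. The pattern matrix method of Sherstov~\cite{Sherstov} and its use by Razborov and Sherstov~\cite{RS} exploit that products of many independent gadgets have a small spectral norm. Recently, Bun and Juvekar~\cite{BJ} showed that a spherical average of a representation behaves like a polynomial of low degree. Section~\ref{sec:sign} builds on this line of ideas. The additional step there is to read off further \emph{low-rank} matrices from a representation, which lets us determine the dimension up to a constant factor.

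\paragraph{Gaps without PCPs.}
Umans~\cite{Umans} obtained polynomial gaps for minimization problems from dispersers, by decoding a short list of candidate witnesses from any cheap solution. Section~\ref{sec:sparse} follows this idea, using the Johnson bound for Reed--Solomon codes. Polynomial gaps have recently also been obtained for lattice and coding problems; see~\cite{Gao,HS} and the references there.

\subsection{Overview of Proof Techniques}\label{sec:overview}

A reduction to the sign rank faces two obstacles. It has to write down every entry of $M$ without knowing a witness. Moreover, signs say nothing about magnitudes, so a representation may place different parts of $M$ on very different scales. We proceed in three steps.

First, we turn \textsc{Exact Cover} into a system of short linear equations. In the positive case, the system has a sparse $0/1$-solution. In the negative case, even approximate nonnegative solutions have many more nonzero entries.

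Second, we encode the system by a partial matrix $P$, so that sparse solutions give completions of low rank. We prove the converse in a form that tolerates unknown magnitudes: each entry of the completion may be multiplied by its own weight, provided that the matrix of weights is balanced and has low rank.

Third, we replace each entry of $P$ by a large block of signs. The block is a threshold function of logarithmically many $\pm1$-valued matrices, which we call \emph{bits}. The value of the entry is hidden in the coefficient of one bit. If the entry is unspecified, all admissible values give the same threshold function, so we can write down the block without knowing the value. For the converse we show that a representation of low dimension is almost uncorrelated with every product of three or more bits. On average it is therefore linear in the bits, and the signs force its coefficients to have the intended ratios. The coefficients of two particular bits form the weights and the weighted completion.

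\paragraph{Notation.}
Expectations over finite sets are uniform. For functions on such a set, let $\langle f,g\rangle=\E[fg]$ and $\|f\|_2^2=\E[f^2]$. Euclidean vectors carry the usual inner product and the length $|\cdot|$. The spectral, Frobenius and nuclear norms of a matrix are $\|\cdot\|_\op$, $\|\cdot\|_F$ and $\|\cdot\|_*$. For a matrix $\Psi$ with $a$ rows and $b$ columns we put
\[
\|\Psi\|=\frac{\|\Psi\|_\op}{\sqrt{ab}}=\max\{\E[f(x)\Psi(x,y)g(y)] \mid \|f\|_2=\|g\|_2=1\}.
\]
This norm is multiplicative under tensor products. We write $\rank_\varepsilon\Psi$ for the least rank of a matrix that differs from $\Psi$ by at most $\varepsilon$ in each entry. All constants in $O(\cdot)$ are absolute.

\section{Balls and Graphs -- Proofs of Theorems~\ref{thm:hyper} and~\ref{thm:graphs}}\label{sec:geometry}

Let $M$ be a sign matrix. The hypergraph $H_M$ has the rows as vertices and the sets $\{i\mid M_{ij}=1\}$ as hyperedges. The graph $G_M$ consists of a clique on the rows, a clique on the columns, and the edges $ij$ with $M_{ij}=1$. Theorems~\ref{thm:hyper} and~\ref{thm:graphs} follow, with a smaller constant $c$, from Theorem~\ref{thm:main} and the next lemma, which is a standard linearization.

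\begin{lemma}
The three numbers $\dim_\F(H_M)$, the sphericity of $G_M$, and the dot product dimension of $G_M$ all lie between $\sr(M)-2$ and $\sr(M)+3$.
\end{lemma}
\begin{proof}
Choose unit vectors $u_i,v_j$ in dimension $\sr(M)$ with $M_{ij}\langle u_i,v_j\rangle>0$. They give a representation by halfspaces. The points $p_i=(u_i/2,0)$ and $c_j=(v_j/2,1/\sqrt2)$ satisfy $|p_i-c_j|^2=1-\langle u_i,v_j\rangle/2$, and two points of the same kind have distance at most~$1$. This settles the upper bound for balls, unit balls and sphericity. For dot products, take $(u_i,1,1,0)$ and $(v_j,1,0,1)$.

Conversely, in each of the five kinds of representation in $\R^d$, row $i$ is a point~$p_i$. For each column $j$, the condition $M_{ij}=1$ says that some linear combination of $1$, $|p_i|^2$ and the coordinates of $p_i$ is nonnegative. After slightly increasing the constant terms, we obtain $\sr(M)\le d+2$. \qed
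\end{proof}

\section{Sparse Solutions}\label{sec:sparse}

A \emph{system} consists of a set $V$ of $\nu$ variables and a family of \emph{constraints}, which are nonempty subsets of $V$ of size at most three. A \emph{solution} is a vector $X\in\{0,1\}^V$ with $\sum_{v\in T}X_v=1$ for every constraint $T$. An \emph{approximate solution} is a vector $X\in\R_{\ge0}^V$ with $|\sum_{v\in T}X_v-1|\le 1/(3\nu)$ for every constraint $T$. The \emph{size} of $X$ is its number of nonzero entries.

We reduce from the \NP-complete problem \textsc{Exact Cover}~\cite{Karp}. An instance consists of a set $b\subseteq\{0,\dots,n-1\}$ and subsets $a_1,\dots,a_n$ of $b$. It is \emph{positive} if some of the $a_i$ partition $b$. By adding empty sets, we may assume that $n$ exceeds any given constant.

\begin{lemma}\label{lem:sparse}
From such an instance and an integer $\rho\ge1$ one can compute, in time polynomial in $n$ and $\rho$, a system and an integer $w\ge1$ with $\rho w\le\nu$ such that:
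\begin{enumerate}
\item[(a)] If the instance is positive, there is a solution of size at most $w$.
\item[(b)] If there is an approximate solution of size at most $\rho w$, the instance is positive.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $R=\rho(n+1)$, $t=4R(n+1)$ and $\ell=2Rt$, and choose a prime $p$ with $\ell tn\le p\le2\ell tn$. Identify a set $a$ with the polynomial $\sum_{k\in a}Z^k$ over $\FF_p$. All polynomials in this proof have degree less than $n$. Since $p>n$, the instance is positive exactly if $b=\sum_i\xi_ia_i$ for some $\xi\in\{0,1\}^n$.

For every pair $(\alpha,\beta)\in\FF_p^2$ we define a directed graph $D_{\alpha\beta}$. Its nodes are the source $(0,0,0)$, the sink $(n,b(\alpha),b(\beta))$, and the inner nodes $(i,x,y)$ with $0<i<n$ and $x,y\in\FF_p$. For each $\xi_i\in\{0,1\}$ there is an arc
\[
(i-1,x,y)\longrightarrow(i,\;x+\xi_i a_i(\alpha),\;y+\xi_i a_i(\beta))
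\]
whenever both nodes exist. All in- and out-degrees are at most two. A node $(i,x,y)$ with $i\ge1$ \emph{uses} the points $(\alpha,x)$ and $(\beta,y)$ of $\FF_p^2$. A set $S\subseteq\FF_p^2$ is \emph{connecting} if every $D_{\alpha\beta}$ has a path from the source to the sink whose nodes use only points of~$S$.

\paragraph{Connecting sets.}
If the instance is positive, the graphs of the $n$ partial sums $s_i=\sum_{k\le i}\xi_ka_k$ form a connecting set of at most $np$ points. We claim that for a negative instance no set $S$ with $|S|\le Rp$ is connecting.

Call a polynomial \emph{popular} if its graph contains at least $p/t$ points of $S$. There are fewer than $\ell$ popular polynomials. Indeed, two graphs share fewer than $n$ points, so $\ell$ of them would cover more than $\ell p/t-\ell^2n/2\ge\ell p/(2t)=Rp$ points of $S$.

Suppose that $D_{\alpha\beta}$ has a path as required, and let $s_1,\dots,s_n$ be the partial sums given by its choices $\xi_i$. We distinguish two cases.
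\begin{itemize}
\item All $s_i$ are popular. Then $\alpha$ is a root of $s_n-b$, which is nonzero because the instance is negative. This accounts for at most a fraction $\ell n/p\le1/t$ of the pairs $(\alpha,\beta)$.
\item Some $s_i$ is not popular. The first such $s_i$ has the form $s$ or $s+a_k$, where $s$ is popular or zero, so it is one of at most $\ell(n+1)$ polynomials. Both $(\alpha,s_i(\alpha))$ and $(\beta,s_i(\beta))$ lie in $S$. This accounts for at most a fraction $\ell(n+1)/t^2=1/2$ of the pairs.
\end{itemize}
As $1/t+1/2<1$, the claim follows.

\paragraph{The system.}
We introduce a variable $e$ for every arc and a variable $\bar v$ for every inner node $v$, separately in each graph, and a variable $\bar u$ for every point $u\in\FF_p^2$. The following sets are constraints:
\begin{itemize}
\item for every source, the set of arcs leaving it;
\item for every inner node $v$, the set consisting of $\bar v$ and the arcs entering $v$, and the set consisting of $\bar v$ and the arcs leaving $v$;
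\item for every arc $e$ and every point $u$ used by its head, the set consisting of $e$, $\bar u$ and a new slack variable.
\end{itemize}
Let $Q$ be the number of variables so far. For every point $u$ we add $Q$ \emph{copies} $u_1,\dots,u_Q$ with the constraints $\{\bar u,u_k\}$. Put $w=Q(n+1)p$. Then $\rho w=QRp\le Qp^2\le\nu$.

For (a), take a connecting set $S$ with $|S|\le np$ and a corresponding path in each graph. Assign $1$ to the arcs of the paths, to $\bar v$ for all inner nodes off the paths, to $\bar u$ for $u\notin S$, and to the copies of the points in $S$. Assign $0$ to the remaining variables of these kinds. The slack variables then take values in $\{0,1\}$, and the size is at most $Q+Qnp\le w$.

For (b), let $X$ be an approximate solution of size at most $QRp$, and put $\tau=1/(3\nu)$. Let $S$ be the set of points all of whose copies are nonzero, so $|S|\le Rp$. By the claim, it suffices to show that $S$ is connecting. For $u\notin S$ we have $X_{\bar u}\ge1-\tau$, and hence $X_e\le2\tau$ for every arc $e$ whose head uses $u$.

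Fix a graph $D_{\alpha\beta}$. Let $I$ be the set of nodes that can be reached from the source through nodes using only points of $S$, and suppose that the sink is not in $I$. Every arc leaving $I$ has value at most $2\tau$. The net outflow is at least $1-\tau$ at the source and at least $-2\tau$ at each inner node. Summing over $I$, and using that there are fewer than $\nu$ arcs and inner nodes in total, we get $1-\tau\le2\tau(\nu-1)$. This contradicts the choice of $\tau$. \qed
\end{proof}

\section{Weighted Completions}\label{sec:completion}

A \emph{partial matrix} $P$ has entries in $\{0,1,*\}$. The entries $*$ are \emph{free} and the others are \emph{specified}. Let $B$ be a positive integer. A \emph{$B$-bounded completion} of $P$ is a matrix with entries in $\{0,1,\dots,B\}$ that agrees with all specified entries. A \emph{$B$-bounded weighted completion} is a pair $(\Lambda,\Gamma)$ of real matrices of the same shape as $P$ such that
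\begin{itemize}
\item $0\le\Gamma_{ij}\le B\Lambda_{ij}$ for all entries,
\item $\Gamma_{ij}=P_{ij}\Lambda_{ij}$ for all specified entries, and
\item the average of each row and of each column of $\Lambda$ lies in $[1,8]$.
\end{itemize}

\begin{lemma}\label{lem:completion}
From a system with sufficiently many variables one can compute, in polynomial time, a partial matrix $P$ and a prime $q\le\nu^{O(1)}$ such that:
\begin{enumerate}
\item[(a)] A solution of size at most $w$ yields a $\nu$-bounded completion of rank at most~$wq$.
\item[(b)] Let $1\le g\le\nu$. If $P$ has a $4\nu$-bounded weighted completion with $\rank_{1/q}\Lambda\le\nu$ and $\rank_{1/q}\Gamma\le gq$, then the system has an approximate solution of size at most $20g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $1/\delta$ be the least power of two that is at least $\nu^{10}$, and let $q$ be a prime between $\delta^{-6}$ and $2\delta^{-6}$. Regard $V$ as a subset of $\FF_q$, and call the elements of $U=V\times\FF_q$ \emph{points}.

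The columns of $P$ are the $q^2$ \emph{lines} $\kappa=\{(v,av+b)\mid v\in V\}$ with $a,b\in\FF_q$. A line contains one point for each variable. A random line contains a given point with probability $1/q$, and two given points with probability at most $1/q^2$.

The rows of $P$ are sparse subsets of $U$. To define them, embed $U$ as a set in a field $\FF$ of characteristic two with $\nu q\le|\FF|<2\nu q$, and fix $W\subseteq\FF$ with $|W|=\delta|\FF|$. Every monic polynomial $\varphi$ of degree $8$ over $\FF$ gives one row $A=\{u\in U\mid\varphi(u)\in W\}$. For a random row, the events $u\in A$ have probability $\delta$ and are $8$-wise independent. Every row satisfies $|A|\le8|W|\le16\delta\nu q$.

Let $T(A,\kappa)$ be the set of variables whose point on $\kappa$ lies in $A$. We put
\[
P_{A,\kappa}=\begin{cases}0&\text{if }T(A,\kappa)=\emptyset,\\ 1&\text{if }T(A,\kappa)\text{ is a constraint},\\ *&\text{otherwise.}\end{cases}
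\]
If $X$ is a solution, then $\sum_{u=(v,x)\in U}X_v\,\one_{u\in A}\one_{u\in\kappa}$ is a $\nu$-bounded completion. It is a sum of at most $wq$ matrices of rank one, which proves (a). For (b), we read an approximate solution off a single column.

\paragraph{Step 1: Choosing a column.}
We regard columns as functions of the row $A$. Put
\[
\chi_u(A)=\frac{\one_{u\in A}-\delta}{\sqrt{\delta(1-\delta)}},\qquad \chi_S=\prod_{u\in S}\chi_u,\qquad\theta=\sqrt{\frac{1-\delta}{\delta}} .
\]
The functions $\chi_S$ with $|S|\le4$ are orthonormal, and $\one_{u\in A}/\delta=1+\theta\chi_u$.

Let $\Lambda'$ and $\Gamma'$ be matrices attaining the two approximate ranks, with column spaces $\mathcal L$ and $\mathcal G$. Write $\pi_{\mathcal L}$ and $\pi_{\mathcal G}$ for the orthogonal projections onto these spaces. Let $\psi$ be the sum of the squares of an orthonormal basis of $\mathcal L$. Then $\E\psi\le\nu$, and $f^2\le\|f\|_2^2\,\psi$ holds pointwise for all $f\in\mathcal L$. The map $\Phi(f)=(\langle f,\chi_u\rangle)_{u\in U}$ is a contraction into $\R^U$. Let $\Pi$ be the $U\times U$ matrix of the orthogonal projection onto $\Phi(\mathcal G)$, so that $\|\Pi\|_F^2=\tr\Pi\le gq$.

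For a line $\kappa$, let $\lambda,\gamma,\lambda',\gamma'$ be its columns in $\Lambda,\Gamma,\Lambda',\Gamma'$, and let $\Omega$ be the set of rows that meet $\kappa$. The following bounds hold on average over $\kappa$:
\begin{align*}
\|\lambda'\|_2^2&\le81\nu, & \E[\psi\one_\Omega]&\le16\delta\nu^2,\\
\sum_{S\subseteq\kappa,\ 1\le|S|\le4}\|\pi_{\mathcal L}\chi_S\|_2^2&\le\nu/q, & \sum_{S\subseteq\kappa,\ 2\le|S|\le4}\|\pi_{\mathcal G}\chi_S\|_2^2&\le\nu/q,\\
\sum_{u,u'\in\kappa,\ u\ne u'}\Pi_{uu'}^2&\le\nu/q, & \sum_{u\in\kappa}\Pi_{uu}&\le g.
\end{align*}
For the first bound, the absolute values in each row and column of $\Lambda'$ have average at most $9$. Thus $\|\Lambda'\|\le9$ by Schur's test, and the mean square of the entries is at most $81\rank\Lambda'$. The second holds because a fixed row meets a random line with probability at most $|A|/q\le16\delta\nu$. The other four follow from the two probabilities for a random line, together with Bessel's inequality or the identity for $\Pi$ above.

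By Markov's inequality, some line $\kappa$ satisfies all six bounds with the right-hand sides multiplied by $10$. We fix this line.

\paragraph{Step 2: The constraints.}
The column $\gamma$ vanishes outside $\Omega$ and is at most $4\nu\lambda$. Hence
\begin{equation}\label{eq:gamma}
\|\gamma\|_2\le4\nu\bigl(\|\lambda'\|_2\sqrt{\E[\psi\one_\Omega]}+1/q\bigr)=O(\nu^{5/2}\sqrt\delta).
\end{equation}
In particular, $\|\gamma'\|_2=O(1)$. Let $S\subseteq\kappa$ with $1\le|S|\le4$. Then
\[
|\langle\lambda,\chi_S\rangle|\le\|\lambda'\|_2\,\|\pi_{\mathcal L}\chi_S\|_2+1/q=O(\nu\delta^3),
\]
and in the same way $\langle\gamma,\chi_S\rangle=O(\nu\delta^3)$ if $|S|\ge2$. Define $y=\theta\,\Phi(\gamma)\in\R^U$. Expanding the density $\prod_{u\in S}(1+\theta\chi_u)$ and using $\theta^4\le\delta^{-2}$, we get
\begin{align}
\E[\lambda\mid S\subseteq A]&=\E\lambda+O(\nu\delta),\label{eq:condl}\\
\E[\gamma\mid S\subseteq A]&=\E\gamma+\sum_{u\in S}y_u+O(\nu\delta).\label{eq:condg}
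\end{align}
Recall that $1\le\E\lambda\le8$. From $0\le\gamma\le4\nu\lambda\sum_{u\in\kappa}\one_{u\in A}$ and \eqref{eq:condl} we obtain $\E\gamma=O(\nu^2\delta)$. Since $y_u=\E[\gamma\mid u\in A]-\E\gamma$, it follows that
\begin{equation}\label{eq:yrange}
-O(\nu^2\delta)\le y_u\le O(\nu)\qquad\text{for all }u\in\kappa.
\end{equation}

Now let $S\subseteq\kappa$ correspond to a constraint. If $A\cap\kappa=S$, then $\gamma(A)=\lambda(A)$. So on the rows containing $S$ we have $|\gamma-\lambda|\le4\nu\lambda\sum_{u\in\kappa\setminus S}\one_{u\in A}$. By \eqref{eq:condl}, applied to the sets $S\cup\{u\}$, the conditional expectation of this bound is $O(\nu^2\delta)$. Comparing \eqref{eq:condl} and \eqref{eq:condg} gives
\begin{equation}\label{eq:yconstraint}
\sum_{u\in S}y_u=\E\lambda+O(\nu^2\delta).
\end{equation}

\paragraph{Step 3: Sparsity.}
We first show that $y$ is small off the line. Let $f$ be a linear combination of the $\chi_u$ with $u\notin\kappa$, and suppose $\|f\|_2=1$. By $3$-wise independence,
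\[
\E[f^2\one_\Omega]\le\sum_{u\in\kappa}\E[f^2\one_{u\in A}]=\nu\delta .
\]
Thus \eqref{eq:gamma} gives $\langle\gamma,f\rangle=O(\nu^3\delta)$. Consequently, the restriction of $y$ to $U\setminus\kappa$ has length $O(\theta\nu^3\delta)=O(\nu^{-2})$.

Next, $|y-\Pi y|\le\theta/q$, because $\theta\,\Phi(\gamma')$ lies in the range of $\Pi$. For $u\in\kappa$ we conclude that
\[
y_u=\Pi_{uu}y_u+\sum_{u'\in\kappa\setminus\{u\}}\Pi_{uu'}y_{u'}+O(\nu^{-2}).
\]
By Cauchy--Schwarz and \eqref{eq:yrange}, the sum is $O(\sqrt{\nu/q}\cdot\nu^{3/2})=O(\nu^{-2})$. Hence $y_u=O(\nu^{-2})$ whenever $\Pi_{uu}\le1/2$. At most $20g$ points of $\kappa$ have $\Pi_{uu}>1/2$.

For a variable $v$ with point $u\in\kappa$, put $X_v=\max(y_u,0)/\E\lambda$ if $\Pi_{uu}>1/2$, and $X_v=0$ otherwise. By \eqref{eq:yrange} and \eqref{eq:yconstraint}, every constraint holds up to $O(\nu^{-2})$. For large $\nu$ this is less than $1/(3\nu)$. \qed
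\end{proof}

\section{Hardness for the Sign Rank -- Proof of Theorem~\ref{thm:main}}\label{sec:sign}

It remains to turn a partial matrix into a sign matrix.

\signrank*

We need two kinds of $\pm1$-valued matrices, which we call large and small bits. The two lemmas describing them are proved in Appendix~\ref{app:gadgets}.

\begin{restatable}[Large bit]{lemma}{largebit}\label{lem:large}
Let $m\ge16$ be a power of four. In time $m^{O(1)}$ one can compute two sets $\mathcal X,\mathcal Y$ of $m^2/4$ unit vectors in $\R^m$ such that the matrix $z(x,y)=\sqrt m\,\langle x,y\rangle$ on $\mathcal X\times\mathcal Y$ has entries $\pm1$ and $\|z\|\le m^{-1/2}$. Moreover, let $A$ be a real $m\times m$ matrix with $\|A\|_\op\le2$, and put
\[
\omega(x,y)=m\langle x,Ay\rangle^2,\qquad\bar\omega=\|A\|_F^2/m .
\]
Then $\|\omega z\|\le20m^{-1/2}$, where the product is entrywise, and
\[
\omega(x,y)=\bar\omega+f(x)+g(y)+\omega^\circ(x,y)
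\]
with $\|f\|_2,\|g\|_2\le8m^{-1/2}$ and $\|\omega^\circ\|\le16/m$.
\end{restatable}

\begin{restatable}[Small bits]{lemma}{smallbits}\label{lem:small}
Let $L\ge3$, and let $m'>2^{12L}$ be a power of two. In time $(m')^{O(1)}$ one can compute sign matrices $z_1,\dots,z_L$ of order $(m')^3$ and rank at most $m'$ such that every entrywise product $z_S=\prod_{a\in S}z_a$ satisfies $\|z_S\|\le(m')^{-\min(|S|,3)/2}$.
\end{restatable}

\subsection{The Construction}\label{sec:construction}

The input consists of a partial matrix $P$, a positive integer $B$, a power of four $r$, and a sufficiently large power of four $s$. We assume that $B,r\le s$ and that $P$ has at most $s$ rows and at most $s$ columns. Define $\Delta,k,T$ by
\[
\Delta=s^3,\qquad 2B\Delta\le2^k<4B\Delta,\qquad 2^T=2s^7 .
\]
We use $L=2(k+T+3)+1$ bits. For large $s$ we have $2^L\le s^{23}$ and $L\le s$. Put
\[
m=m_0=s^{280},\qquad m_1=m/r,\qquad m'=m/s^2 .
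\]
The bits $z_0$ and $z_1$ are large bits of dimensions $m_0$ and $m_1$. The other $L-2$ bits are small bits with parameter $m'$.

All bits are viewed as matrices on a common domain. Its rows are triples $x=(x_0,x_1,x')$ and its columns are triples $y=(y_0,y_1,y')$. The bit $z_0$ reads $(x_0,y_0)$, the bit $z_1$ reads $(x_1,y_1)$, and the small bits read $(x',y')$. Since $m_0,m_1\ge m'$, every set $S$ of bits satisfies
\begin{equation}\label{eq:zS}
\|z_S\|\le(m')^{-\min(|S|,3)/2}.
\end{equation}

One small bit $z_*$ is the \emph{tie-breaker}. The other bits are grouped into pairs. For each entry $(i,j)$ of $P$, every pair $t$ gets a \emph{height} $h_t$ as follows.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l@{\qquad}l@{\qquad}l}
\hline
&$P_{ij}$ specified&$P_{ij}$ free\\
\hline
the \emph{main} pair, containing $z_0$&$2^k$&$2^k$\\
the \emph{witness} pair, containing $z_1$&$1+\Delta P_{ij}$&$1$\\
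$k+1$ \emph{ladder} pairs&$1,1,2,4,\dots,2^{k-1}$&$0,\dots,0$\\
$T$ \emph{chain} pairs&$2^{-1},\dots,2^{-T}$&$2^{-1},\dots,2^{-T}$\\
\hline
\end{tabular}
\end{center}
For $\sigma\in\{\pm1\}^L$, let $\zeta_t\in\{-1,0,1\}$ be the mean of the two signs of the pair $t$, and put
\begin{equation}\label{eq:F}
F_{ij}(\sigma)=\operatorname{sign}\Bigl(\sum_t h_t\zeta_t+2^{-T-1}\sigma_*\Bigr).
\end{equation}
The argument is an odd multiple of $2^{-T-1}$, so it is never zero, and $F_{ij}(-\sigma)=-F_{ij}(\sigma)$. Writing $z(x,y)$ for the vector of all bits, we define the sign matrix
\[
M_{(i,x),(j,y)}=F_{ij}(z(x,y)).
\]
It can be computed in time $s^{O(1)}$.

\begin{lemma}\label{lem:if}
If $P$ has a $B$-bounded completion of rank less than $r$, then $\sr(M)\le3m$.
\end{lemma}
\begin{proof}
Let $Y$ be the completion. Replace the height of the witness pair by $1+\Delta Y_{ij}$, which is an integer between $1$ and $2^k-1$. This changes nothing at specified entries. At a free entry, the chain and the tie-breaker together contribute less than $1$ in absolute value. So the sign in \eqref{eq:F} is $\zeta_\main$ if this is nonzero, otherwise $\zeta_\wit$ if this is nonzero, and otherwise it does not involve the witness pair. Hence $F_{ij}$ is unchanged there as well.

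With the new heights, the argument in \eqref{eq:F} is a real matrix with sign pattern $M$. It is a sum of $L$ tensor products, each of a matrix of coefficients, shaped like $P$, with one bit. The term of $z_0$ has rank at most $1\cdot m$. The term of $z_1$ has rank at most $r\cdot m_1=m$. The remaining terms have total rank at most $Lsm'\le m$. \qed
\end{proof}

\subsection{Recovering a Weighted Completion}

We use three classical facts.
\begin{itemize}
\item \emph{Forster's theorem}~\cite{Forster}. Suppose that a finite set of at least $D$ vectors $u_x\in\R^D$ is given, any $D$ of which are linearly independent. Then there is an invertible matrix $Q$ such that the unit vectors $\bar u_x=Qu_x/|Qu_x|$ satisfy $\E[\bar u_x\bar u_x^\top]=I/D$.
\item \emph{Sinkhorn's theorem}~\cite{Sinkhorn}. The rows and columns of a rectangular matrix with positive entries can be scaled by positive numbers so that every row and every column has average $1$.
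\item \emph{Mirsky's theorem}~\cite{Mirsky}. In the nuclear norm, the distance from a matrix to the matrices of rank at most $D$ is the sum of all but its $D$ largest singular values.
\end{itemize}

\begin{lemma}\label{lem:onlyif}
Let $C\le s$ be a positive integer. If $\sr(M)\le Cm$, then $P$ has a $4B$-bounded weighted completion with $\rank_{1/s}\Lambda\le C$ and $\rank_{1/s}\Gamma\le Cr$.
\end{lemma}
\begin{proof}
Put $D=Cm$ and $\eta=s^{-6}$. Let $K$ be a matrix with sign pattern $M$ whose entries are inner products of vectors in $\R^D$. By a small perturbation we may assume that any $D$ of the row vectors are linearly independent. Scaling rows and columns of $K$ by positive numbers preserves its signs and its rank.

\paragraph{Step 1: Normalization.}
Apply Forster's theorem separately for each $i$ to the vectors of the rows $(i,x)$, and scale these rows accordingly. Afterwards
\[
K_{(i,x),(j,y)}=\langle\bar u_{i,x},v_{i,j,y}\rangle,\qquad|\bar u_{i,x}|=1,\qquad\E_x[\bar u_{i,x}\bar u_{i,x}^\top]=I/D,
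\]
for suitable vectors $v_{i,j,y}$. Every nonzero vector $v$ satisfies
\[
\E_x|\langle\bar u_{i,x},v\rangle|\ge\E_x\langle\bar u_{i,x},v\rangle^2/|v|=|v|/D .
\]
Now apply Sinkhorn's theorem to the positive matrix $\E_x|K_{(i,x),(j,y)}|$, whose rows are indexed by $i$ and whose columns are indexed by $(j,y)$. Scale $K$ by the same factors, and absorb them into the vectors $v_{i,j,y}$. The scaled matrix has at most $s$ rows and column averages $1$, so its entries are at most $s$. Therefore $|v_{i,j,y}|\le Ds\le s^4m'$.

Let $K^{ij}(x,y)$ be the block of $K$ at $(i,j)$, and put $\mu_{ij}=\E|K^{ij}|\le s$. All rows and columns of the matrix $(\mu_{ij})$ have average $1$. Applying the definition of $\|\Psi\|$ to each coordinate of the vectors, and then Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:corr}
|\E[K^{ij}\Psi]|\le s^4m'\,\|\Psi\|\qquad\text{for every matrix }\Psi .
\end{equation}
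The same bound holds for every submatrix of $K^{ij}$.

\paragraph{Step 2: Only the linear terms matter.}
In Steps 2 and 3 we fix an entry $(i,j)$ and write $K,F,\mu$ for $K^{ij},F_{ij},\mu_{ij}$. Define the \emph{weight} of a bit by $w_a=\E[Kz_a]$.

Let $b\in\{0,1\}$, and let $\omega=\omega(x_b,y_b)$ be one of the nonnegative functions that Lemma~\ref{lem:large} associates with $z_b$. Note that $0\le\bar\omega\le4$ and $\|\omega\|=O(1)$. The choice $A=I$ gives $\omega=\bar\omega=1$. We claim that
\begin{equation}\label{eq:errors}
\sum_{|S|\ge3}|\E[K\omega z_S]|+\sum_{a\ne b}|\E[K\omega z_a]-\bar\omega w_a|\le\eta .
\end{equation}

Let $|S|\ge3$. If $b\notin S$, then $\|\omega z_S\|=\|\omega\|\,\|z_S\|$. If $b\in S$, then $\|\omega z_S\|=\|\omega z_b\|\,\|z_{S\setminus\{b\}}\|$. By Lemma~\ref{lem:large} and \eqref{eq:zS}, both are $O((m')^{-3/2})$. So \eqref{eq:corr} bounds the term of $S$ by $O(s^4(m')^{-1/2})$.

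For $a\ne b$ we use $\omega-\bar\omega=f+g+\omega^\circ$. Again $\|\omega^\circ z_a\|=O((m')^{-3/2})$. To handle $f$, put $\varphi(x_b)=\E[Kz_a\mid x_b]$. Then $\E|\varphi|\le\mu\le s$. Moreover, \eqref{eq:corr} for the submatrix with $x_b$ fixed gives $|\varphi|\le s^4(m')^{1/2}$. Hence $\|\varphi\|_2^2\le s^5(m')^{1/2}$ and
\[
|\E[Kfz_a]|=|\E[f\varphi]|\le\|f\|_2\|\varphi\|_2=O(s^{5/2}(m')^{-1/4}).
\]
The term with $g$ is treated in the same way, fixing $y_b$.

Altogether, \eqref{eq:errors} has at most $2^L\le s^{23}$ terms, and each is $O(s^4(m')^{-1/4})$ with $m'=s^{278}$. This proves the claim.

Now let $\sigma\in\{\pm1\}^L$ with $F(\sigma)=1$. The block $K$ is positive where $z=\sigma$ and negative where $z=-\sigma$. Thus $K\omega$ has nonnegative inner product with
\[
2^{L-1}(\one_{z=\sigma}-\one_{z=-\sigma})=\sum_{|S|\text{ odd}}\sigma_Sz_S .
\]
Together with \eqref{eq:errors}, this yields
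\begin{equation}\label{eq:master}
\sigma_b\,\E[K\omega z_b]+\bar\omega\sum_{a\ne b}\sigma_aw_a\ge-\eta\qquad\text{whenever }F(\sigma)=1 .
\end{equation}

\paragraph{Step 3: The weights have the intended ratios.}
If the two bits of a pair have opposite signs in $\sigma$, then flipping both does not change $F(\sigma)$. Averaging the two instances of \eqref{eq:master} \emph{cancels} this pair. Let $W_t$ be the sum of the two weights of the pair $t$. With $\omega=1$ we obtain, for all $\zeta_t\in\{-1,0,1\}$ and $\sigma_*=\pm1$,
\begin{equation}\label{eq:pairs}
\sum_th_t\zeta_t+2^{-T-1}\sigma_*>0\quad\Longrightarrow\quad\sum_tW_t\zeta_t+w_*\sigma_*\ge-\eta .
\end{equation}

The chain forces the tie-breaker to be negligible, by the usual doubling argument for threshold functions. For $1\le t\le T+1$, let $S_t$ be $w_*$ plus the weights of the chain pairs of height at most $2^{-t}$. Each chain pair is higher than all later ones and the tie-breaker together. So \eqref{eq:pairs} gives $S_t-S_{t+1}\ge S_{t+1}-\eta$, that is, $S_t-\eta\ge2(S_{t+1}-\eta)$. Similarly, $S_1-\eta\le W_\main\le2\mu\le2s$. It follows that $2^T(w_*-\eta)\le2s$, and thus $w_*\le2\eta$. Taking all $\zeta_t=0$ shows $w_*\ge-\eta$. With $\sigma_*=1$, implication \eqref{eq:pairs} now gives
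\begin{equation}\label{eq:weak}
\sum_th_t\zeta_t\ge0\quad\Longrightarrow\quad\sum_tW_t\zeta_t\ge-3\eta .
\end{equation}
In particular, two disjoint sets of pairs with the same total height have the same total weight, up to $3\eta$.

Next, let all pairs have opposite signs in $\sigma$, and let $\sigma_*=1$, so that $F(\sigma)=1$. Cancel all pairs except one pair $\{a,a'\}$, which we orient in both ways. With $\omega=1$ we get $|w_a-w_{a'}|\le3\eta$. So each weight is half of the weight of its pair, up to $O(\eta)$. With a general $\omega$ and the pair $\{b,b'\}$ containing $b$, we get $|\E[K\omega z_b]-\bar\omega w_{b'}|\le9\eta$. Hence
\begin{equation}\label{eq:pinned}
\E[K\omega z_b]=\bar\omega w_b+O(\eta).
\end{equation}

Suppose that $P_{ij}$ is specified, and let $\ell$ be the weight of the first ladder pair. Each further ladder pair is as high as all earlier ones together. By induction, every ladder pair satisfies $|W_t-h_t\ell|\le3\eta h_t$. (The error is zero for the first pair, which leaves room for the new error $3\eta$ in each step.) The heights of the main pair and the witness pair are total heights of sets of ladder pairs, so these two pairs satisfy $|W_t-h_t\ell|\le6\eta h_t$. Therefore
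\begin{equation}\label{eq:ratio}
w_1=(1+\Delta P_{ij})\,2^{-k}w_0+O(\Delta\eta)\qquad\text{if }P_{ij}\text{ is specified}.
\end{equation}
For every entry, specified or free, \eqref{eq:weak} gives
\begin{equation}\label{eq:free}
-O(\eta)\le w_1\le w_0+O(\eta).
\end{equation}

Finally, we compare $w_0$ with $\mu=\E[K\,F(z)]$. The Fourier coefficients of $F$ are at most $1$ in absolute value and vanish on sets of even size. So \eqref{eq:errors} implies $\mu\le\sum_a|w_a|+\eta$. Since $W_t\ge-3\eta$ for all $t$, this is at most $\sum_tW_t+O(L\eta)$. The witness pair, the whole ladder, and the whole chain each have height at most $2^k$, and thus weight at most $W_\main+3\eta$. We conclude that
\begin{equation}\label{eq:mass}
\mu-O(s\eta)\le8w_0\le8\mu .
\end{equation}

\paragraph{Step 4: The weights of a large bit form a matrix of low rank.}
Let $b\in\{0,1\}$, and let $\mathbf w_b=(w_b^{ij})$ be the matrix of the weights of $z_b$ in all blocks. Define the $m_b\times m_b$ matrices
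\[
\widehat K^{ij}=m_b^{3/2}\,\E\bigl[K^{ij}(x,y)\,x_by_b^\top\bigr].
\]
The block matrix $\widehat K=(\widehat K^{ij})$ arises from the whole matrix $K$ by one multiplication from the left and one from the right. Hence it has rank at most $D$.

Let $Z$ be any $m_b\times m_b$ matrix with $\|Z\|_\op\le1$, and let $\omega_\pm$ belong to $A=I\pm Z$. As $z_b^2=1$, we have
\[
(\omega_+-\omega_-)z_b=4\sqrt{m_b}\,\langle x_b,Zy_b\rangle,\qquad\bar\omega_+-\bar\omega_-=4\tr Z/m_b .
\]
Subtracting the two instances of \eqref{eq:pinned} gives $\tr\bigl(Z^\top(\widehat K^{ij}-w_b^{ij}I)\bigr)=O(\eta m_b)$. Since $Z$ was arbitrary, $\|\widehat K^{ij}-w_b^{ij}I\|_*=O(\eta m_b)$. There are at most $s^2$ blocks, so
\[
\|\widehat K-\mathbf w_b\otimes I\|_*=O(s^2\eta\,m_b).
\]
Each singular value of $\mathbf w_b$ occurs $m_b$ times in $\mathbf w_b\otimes I$, and $D/m_b$ is an integer. By Mirsky's theorem, all but the $D/m_b$ largest singular values of $\mathbf w_b$ are $O(s^2\eta)$. Deleting them changes each entry by $O(s^2\eta)$. Up to this error in each entry, $\mathbf w_0$ has rank at most $C$ and $\mathbf w_1$ has rank at most $Cr$.

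\paragraph{Step 5: The weighted completion.}
Let $\Lambda_{ij}$ be the point of $[\mu_{ij},8\mu_{ij}]$ closest to $8w_0^{ij}$. Then the row and column averages of $\Lambda$ lie in $[1,8]$, and $\Lambda_{ij}=8w_0^{ij}+O(s\eta)$ by \eqref{eq:mass}.

Put $\widetilde\Gamma=8(2^k/\Delta)\,\mathbf w_1$, and recall that $2^k/\Delta<4B\le4s$. At a specified entry, \eqref{eq:ratio} gives
\[
\widetilde\Gamma_{ij}=(P_{ij}+1/\Delta)\Lambda_{ij}+O(s^4\eta)=P_{ij}\Lambda_{ij}+O(s^{-2}).
\]
At a free entry, \eqref{eq:free} shows that $\widetilde\Gamma_{ij}$ is within $O(s^2\eta)$ of the interval $[0,4B\Lambda_{ij}]$. Moving each entry of $\widetilde\Gamma$ by $O(s^{-2})$, we thus obtain a $4B$-bounded weighted completion $(\Lambda,\Gamma)$. By Step~4, the matrices $\Lambda$ and $\Gamma$ are entrywise within $O(s^{-2})$ of matrices of rank at most $C$ and $Cr$, respectively. For large $s$ this error is less than $1/s$. \qed
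\end{proof}

\subsection{Combining the Reductions}

\begin{proof}[of Theorem~\ref{thm:main}]
Take an instance of \textsc{Exact Cover} with $n$ sufficiently large. Lemma~\ref{lem:sparse} with $\rho=80n$ gives a system and an integer $w$ with $80nw\le\nu$. Lemma~\ref{lem:completion} gives $P$ and $q$. Let $B=\nu$, and let $r$ be the power of four with $wq<r\le4wq$. Let $s$ be the least power of four that is at least $B$, $r$, $q$, and the numbers of rows and of columns of $P$. Construct $M$ and $m$ as in Section~\ref{sec:construction}. All of this takes time $n^{O(1)}$.

If the instance is positive, then the system has a solution of size at most $w$, so $P$ has a $B$-bounded completion of rank at most $wq<r$. By Lemma~\ref{lem:if}, $\sr(M)\le3m$.

Conversely, suppose that $\sr(M)\le nm$. Lemma~\ref{lem:onlyif} gives a $4\nu$-bounded weighted completion with $\rank_{1/q}\Lambda\le n\le\nu$ and $\rank_{1/q}\Gamma\le nr\le4nwq$. Lemma~\ref{lem:completion} with $g=4nw$ yields an approximate solution of size at most $80nw=\rho w$. By Lemma~\ref{lem:sparse}, the instance is positive.

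Repeating rows or columns makes $M$ square without changing its sign rank. Its order $N$ is at most $n^a$ for an absolute constant $a$. With $d=3m$ and $c=1/(2a)$, we have $N^cd\le3\sqrt n\,m\le nm$, and the theorem follows. \qed
\end{proof}

\section{Future directions}

Several questions remain. Our exponent $c$ is far from the algorithmic factor $O(N/\log N)$, and it is natural to ask for hardness within $N^{1-\varepsilon}$. Already a factor beyond $\sqrt N$ seems to call for new lower bound methods, since Forster's spectral bound stops there.

In our positive instances the dimension is a power of $N$. Is it also hard to distinguish hypergraphs of halfplanes from hypergraphs with no representation by halfspaces in $\R^d$, for every constant $d$? This would give one hardness proof for all families that are defined by a polynomial inequality of bounded degree and that can represent all halfplane hypergraphs. Lastly, exact recognition is \ER-hard, whereas our reduction only shows \NP-hardness. We do not know whether approximating the sign rank within a large factor is \ER-hard.

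\clearpage
\normalsize
\appendix

\section{Details of Lemmas~\ref{lem:large} and~\ref{lem:small}}\label{app:gadgets}

\largebit*
\begin{proof}
The Kerdock code~\cite{Kerdock} of length $m$ yields $m/2$ orthonormal bases of $\R^m$ with coordinates $\pm m^{-1/2}$ that are \emph{mutually unbiased}: vectors from different bases have inner product $\pm m^{-1/2}$, see~\cite{CCKS}. The code is given by explicit quadratic forms over $\FF_2$, and the bases can be listed in time $m^{O(1)}$. Let $\mathcal X$ be the union of half of these bases and $\mathcal Y$ the union of the other half. Then $z=\pm1$.

We repeatedly use the following observation. If two families of vectors $(p_x)_{x\in\mathcal X}$ and $(q_y)_{y\in\mathcal Y}$ have Gram matrices of spectral norm at most $\beta$, then for every matrix $Z$ and every vector $e$,
\begin{equation}\label{eq:gram}
\bigl\|(\langle p_x,Zq_y\rangle)_{x,y}\bigr\|\le\frac{4\beta}{m^2}\|Z\|_\op,\qquad\E_x\langle p_x,e\rangle^2\le\frac{4\beta}{m^2}|e|^2 .
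\end{equation}
The Gram matrices below are computed for $\mathcal X$; those for $\mathcal Y$ obey the same bounds.

Since $\sum_xxx^\top=(m/4)I$, the Gram matrix $G$ of $\mathcal X$ has norm $m/4$. So \eqref{eq:gram} gives $\|z\|\le m^{-1/2}$.

For distinct $x,\tilde x\in\mathcal X$ we have $\langle x,\tilde x\rangle^3=\langle x,\tilde x\rangle/m$. Thus the vectors $x^{\otimes3}$ have the Gram matrix $G/m+(1-1/m)I$, whose norm is at most $5/4$. As
\[
\omega z=m^{3/2}\langle x^{\otimes3},(A\otimes A\otimes I)y^{\otimes3}\rangle,
\]
we obtain $\|\omega z\|\le m^{3/2}\cdot(5/m^2)\cdot4=20m^{-1/2}$.

Let $\iota=\sum_ke_k\otimes e_k$, so that $|\iota|^2=m$, and put $x^\circ=x\otimes x-\iota/m$. Then $\langle x^\circ,\tilde x^\circ\rangle=\langle x,\tilde x\rangle^2-1/m$. This vanishes for vectors from different bases, and within one basis it gives a projection matrix. So the Gram matrix of the $x^\circ$ has norm~$1$. With $Z=A\otimes A$ we have
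\[
\omega=m\langle x\otimes x,Z(y\otimes y)\rangle=\frac{\langle\iota,Z\iota\rangle}{m}+\langle x^\circ,Z\iota\rangle+\langle Z^\top\iota,y^\circ\rangle+m\langle x^\circ,Zy^\circ\rangle .
\]
The first term equals $\bar\omega$. We call the others $f$, $g$ and $\omega^\circ$. Since $\|Z\|_\op\le4$, \eqref{eq:gram} gives $\|f\|_2^2,\|g\|_2^2\le64/m$ and $\|\omega^\circ\|\le16/m$. \qed
\end{proof}

\smallbits*
\begin{proof}
Let $\FF=\FF_2(\vartheta)$ be the field with $m'$ elements, which can be found by exhaustive search, and let $\Tr\colon\FF\to\FF_2$ be its trace. The element $\vartheta$ has degree greater than $12L$ over $\FF_2$. For $1\le a\le L$ put $v_a=(\vartheta^a,\vartheta^{2a},\vartheta^{3a})^\top$, and define
\[
z_a(x,y)=(-1)^{\Tr(x^\top v_av_a^\top y)}\qquad\text{for }x,y\in\FF^3 .
\]
The row of $x$ depends only on $x^\top v_a$, so $z_a$ has rank at most $m'$.

The product $z_S$ equals $(-1)^{\Tr(x^\top Q_Sy)}$ with $Q_S=\sum_{a\in S}v_av_a^\top$. After invertible linear substitutions for $x$ and $y$, it is a tensor product of $\rank Q_S$ Hadamard matrices of order $m'$ and an all-ones matrix. Thus $\|z_S\|=(m')^{-(\rank Q_S)/2}$, and it remains to show that $\rank Q_S=\min(|S|,3)$.

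For $a<b<c$, the determinant $\det(v_a,v_b,v_c)$ is a polynomial in $\vartheta$ over $\FF_2$ of degree exactly $a+2b+3c$. It is therefore nonzero, and any three of the vectors are linearly independent. This settles the case $|S|\le3$. For larger $S$, the Cauchy--Binet formula gives
\[
\det Q_S=\sum_{a<b<c\text{ in }S}\det(v_a,v_b,v_c)^2 .
\]
The three largest elements of $S$ contribute the only term of highest degree, and this degree is at most $12L$. Hence $\det Q_S\ne0$. \qed
\end{proof}

\end{document}
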